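\documentclass[onecolumn]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lem}{Lemma}
\newtheorem{asm}{Assumption}
\newtheorem{obs}{Observation}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\Large \bf Linear Arboricity of Graphs up to a Polylogarithmic Term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{linear forest} is a graph whose components are paths. The \emph{linear arboricity} $la(G)$ is the least number of linear forests into which the edges of $G$ can be partitioned. Every graph of maximum degree $\Delta$ has $la(G)\ge\Delta/2$, and Akiyama, Exoo and Harary conjectured that $la(G)\le\lceil(\Delta+1)/2\rceil$. The known upper bounds exceed $\Delta/2$ by $O(\sqrt{\Delta}\log^4\Delta)$, or by $O(\log n)$ for graphs on $n$ vertices. We prove the conjecture up to an additive term that is polylogarithmic in $\Delta$ and independent of $n$: every graph satisfies $la(G)\le\Delta/2+O(\log^7\Delta)$. We obtain this from the corresponding result for digraphs.
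\end{abstract}

\section{Introduction}

Graphs in this paper are finite, with no loops or parallel edges, and logarithms are natural. A \emph{linear forest} is a union of vertex disjoint paths. The \emph{linear arboricity} $la(G)$, introduced by Harary \cite{Har}, is the least number of colors needed to color the edges of $G$ so that each color class is a linear forest. Let $\Delta$ be the maximum degree of $G$. A color can appear at most twice at a vertex, so $la(G)\ge\lceil\Delta/2\rceil$. The parameter is closely tied to the acyclic chromatic index $a'(G)$, the least number of colors in a proper edge coloring in which any two color classes form a linear forest. Pairing up the colors gives $la(G)\le\lceil a'(G)/2\rceil$.

The \emph{linear arboricity conjecture} of Akiyama, Exoo and Harary \cite{AEH} asserts that $la(G)\le\lceil(\Delta+1)/2\rceil$ for every $G$. Alon \cite{Alon} proved that $la(G)\le\Delta/2+O(\Delta\log\log\Delta/\log\Delta)$. The error term was lowered to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer \cite{AS}, and to $O(\Delta^{2/3-\alpha})$, for some $\alpha>0$, by Ferber, Fox and Jain \cite{FFJ}. To our knowledge the best bound in terms of $\Delta$ alone is that of Lang and Postle \cite{LP}, whose error term is $3\sqrt{\Delta}\log^4\Delta$ for large $\Delta$. Recently Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{CDG} obtained the error term $O(\log n)$, where $n$ is the number of vertices. This is a great improvement unless $n$ is very large compared with $\Delta$. It leaves open whether the error can be made polylogarithmic in $\Delta$, or even $O(\Delta^{1/2-\alpha})$, for all graphs.

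The conjecture is known for several classes of graphs. It holds for $\Delta\le6$ and for $\Delta\in\{8,10\}$ \cite{AEH,AEH2,EP,Gul}, for planar graphs \cite{Wu,WW}, and for large dense quasirandom regular graphs \cite{GKO}. Basavaraju, Bishnu, Francis and Pattanayak \cite{BBFP} proved it for 3-degenerate graphs, and Wdowienski \cite{Wdo} for $k$-degenerate graphs with $\Delta\ge4k-2$. Computing $la(G)$ is NP-hard \cite{Per}. A version of the problem for digraphs was raised by Nakayama and P\'eroche \cite{NP}.

\medskip
\noindent\textbf{Our Result:} We determine the linear arboricity of every graph up to an additive term polylogarithmic in its maximum degree.

\begin{thm}\label{thm:main}
There is an absolute constant $K$ such that every graph $G$ with maximum degree $\Delta\ge2$ satisfies $la(G)\le\Delta/2+K\log^7\Delta$.
\end{thm}

A \emph{directed linear forest} is a union of vertex disjoint directed paths. Our digraphs have no loops and no repeated arcs, though they may have pairs of opposite arcs. We actually prove the following stronger statement.

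\begin{thm}\label{thm:dir}
There is an absolute constant $K'$ with the following property. If all indegrees and outdegrees of a digraph are at most $d$, where $d\ge2$, then its arcs can be partitioned into at most $d+K'\log^7d$ directed linear forests.
\end{thm}

We borrow the notion of a critical path from the method by which Basavaraju and Chandran \cite{BC} proved that $a'(G)\le\Delta+1$ for 2-degenerate graphs. In their method, a candidate color fails for an edge only if a \emph{critical path} joins the ends of the edge. Such a path is determined by its colors and one of its ends, so one obstruction excludes all others of the same kind at that vertex. The remaining difficulties are removed by exchanging colors among edges, with no new color being introduced. In our proof, each color carries weights on the edges for which it is valid, and we color a few edges at random according to these weights. By the uniqueness of critical paths, avoiding cycles costs each vertex the weight of only one edge per color and round. After each round we repair the random errors by exchanging weight along alternating paths, that is, by a flow.

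Coloring in random rounds is the semi-random method of R\"odl \cite{Rodl} and Kahn \cite{Kahn}, which is also used in \cite{FFJ,LP}. There the errors at a vertex are carried from round to round, and they are of square root size. The new point here is that the repairing flow exists whatever the number of vertices. The reason is that the error across a cut comes only from the edges of the cut and from the weight already lost. Comparing sampling errors with the size of a cut is familiar from the work of Karger \cite{Kar} and of Goel, Kapralov and Khanna \cite{GKK}. To handle all cuts with the Local Lemma we describe each cut approximately by a small sample of its vertices, in the manner of the container arguments of Kleitman and Winston \cite{KW} and Sapozhenko \cite{Sap}.

\medskip
\noindent\textbf{Remark:} The exact conjecture is not settled by Theorem \ref{thm:main}. The bound of \cite{CDG} remains the better one when $\log n$ is small compared with $\log^7\Delta$. We have not tried to optimize the constants or the exponent $7$.

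\section{Preliminaries}

Let $D$ be a $d$-regular digraph, so that every indegree and every outdegree equals $d$. Its \emph{split graph} $H$ is the bipartite graph with sides $X=\{u^+:u\in V(D)\}$ and $Y=\{u^-:u\in V(D)\}$ which has an edge $u^+v^-$ for each arc $uv$. It is simple and $d$-regular. We identify the arcs of $D$ with the edges of $H$.

For $Q\subseteq V(H)$, let $\partial Q$ be the set of edges of $H$ with exactly one end in $Q$. If $W$ is a function on $E(H)$, then $W(E')$ is its sum over an edge set $E'$, $W(v)$ is its sum over the edges at $v$, and $W(A,B)$ is its sum over the edges between $A$ and $B$. We write $W(v,B)$ for $W(\{v\},B)$. Functions on vertices are extended to sets by summation in the same way.

\medskip
\noindent\textbf{Partial Coloring:} A partial coloring with $t$ colors is a list $F_1,\dots,F_t$ of arc disjoint spanning directed linear forests of $D$. Isolated vertices count as paths. The vertex $u^+$ is \emph{$i$-open} if $u$ is the last vertex of a path of $F_i$, and $u^-$ is \emph{$i$-open} if $u$ is the first vertex of such a path. Thus a vertex of $H$ is $i$-open precisely when no edge at it has color $i$. Following \cite{BC}, we call $i$ a \emph{candidate} for an uncolored edge if both ends of the edge are $i$-open. A candidate $i$ is \emph{valid} if adding the edge to $F_i$ creates no cycle.

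\medskip
\noindent\textbf{Critical Path:} An \emph{$i$-critical path} for the arc $uv$ is a component of $F_i$ that starts at $v$ and ends at $u$. The next two facts are the one-color analogues of the basic facts of \cite{BC}. They hold because each vertex lies on exactly one path of $F_i$.

\begin{fact}\label{fact:valid}
A candidate $i$ is valid for an edge if and only if the edge has no $i$-critical path.
\end{fact}

\begin{fact}\label{fact:unique}
At each vertex of $H$, at most one edge has an $i$-critical path.
\end{fact}

\noindent\textbf{State:} A \emph{$(w,\eps,m)$-state} is a partial coloring together with a function $W_i:E(H)\to[0,w]$ for each color $i$, such that:
\begin{enumerate}
\item[(S1)] $W_i(e)>0$ only if $e$ is uncolored and $i$ is a valid candidate for $e$;
\item[(S2)] $1-\eps\le W_i(v)\le1$ for every $i$-open vertex $v$;
\item[(S3)] every vertex of $H$ is $i$-open for at most $m$ colors $i$.
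\end{enumerate}

\noindent\textbf{Weight Exchange:} We restore (S2) by means of the following case of Hoffman's circulation theorem \cite{Hof}.

\begin{fact}\label{fact:flow}
Let a bipartite graph with sides $X',Y'$ have edge capacities $\Gamma\ge0$, and let $0\le h\le1$. Suppose that for all $A\subseteq X'$ and $B\subseteq Y'$,
\[
h|A|\le|B|+\Gamma(A,Y'\setminus B)\qquad\text{and}\qquad h|B|\le|A|+\Gamma(X'\setminus A,B).
\]
Then there is a function $W$ on the edges with $0\le W\le\Gamma$ and $h\le W(v)\le1$ for every vertex $v$.
\end{fact}

\noindent\textbf{Probabilistic Tools:} We need the Chernoff bounds and the Local Lemma (see \cite{AS}), and the exponential Efron--Stein inequality of Boucheron, Lugosi and Massart \cite[Theorem 2]{BLM}.

\begin{fact}\label{fact:chernoff}
Let $T$ be a sum of independent random variables with values in $[0,w]$. If $\Ex T\ge\mu$, then $\Pro(T\le2\mu/3)\le\exp(-\mu/(18w))$. If $\Ex T\le\mu$, then $\Pro(T\ge2\mu)\le\exp(-\mu/(3w))$.
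\end{fact}

\begin{fact}\label{fact:lll}
Let $N\ge12$. Consider finitely many events determined by independent variables, each event having a positive integer \emph{size}. Suppose that an event of size $s$ depends on at most $Ns$ variables and has probability at most $N^{-3s}$. Suppose also that each variable is involved in at most $N^s$ events of size $s$, for every $s$. Then with positive probability none of the events occurs.
\end{fact}

To deduce Fact \ref{fact:lll} from the general Local Lemma, give an event of size $s$ the weight $x=(2N^{-3})^s$. The events sharing a variable with it have total weight at most $Ns\sum_{r\ge1}(2N^{-2})^r\le4s/N$. The product of $1-x$ over those events is therefore at least $\exp(-8s/N)\ge2^{-s}$, as required.

\begin{fact}\label{fact:blm}
Let $Z$ be a function of finitely many independent variables $\xi=(\xi_\alpha)$. Let $Z^{(\alpha)}$ be its value when $\xi_\alpha$ is replaced by an independent copy, and put $V_+=\sum_\alpha\Ex[(Z-Z^{(\alpha)})_+^2\mid\xi]$. Then for $\theta>0$ and $0<\lambda<1/\theta$,
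\[
\log\Ex\exp(\lambda(Z-\Ex Z))\le\frac{\lambda\theta}{1-\lambda\theta}\,\log\Ex\exp(\lambda V_+/\theta).
\]
\end{fact}

All our concentration estimates for the random coloring come from the following lemma. Let $\Omega$ be a finite set with some distinguished subsets called \emph{classes}, each element lying in at most three classes. Two distinct elements \emph{conflict} if they share a class. Activate each $\alpha\in\Omega$ independently with probability $q_\alpha$. Let $M$ be the set of activated elements that conflict with no activated element.

\begin{lem}\label{lem:conc}
Suppose that for each $\alpha$, the sum of $q_\beta$ over the elements $\beta$ conflicting with $\alpha$ is at most $1$. Let $\varphi$ be a real function on conflict-free sets such that $|\varphi(I)-\varphi(I\setminus\{\alpha\})|\le c_\alpha\le c$ whenever $\alpha\in I$. Put $Z=\varphi(M)$ and $\sigma^2=\sum_\alpha q_\alpha c_\alpha^2$. Then
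\[
\Ex\exp(\lambda(Z-\Ex Z))\le\exp(50\lambda^2\sigma^2)\qquad\text{for }|\lambda|\le1/(5c).
\]
\end{lem}
\begin{proof}
By scaling and by changing the sign of $\varphi$, we may take $c=1$ and $\lambda>0$. Let $\xi_\alpha$ be the indicator that $\alpha$ is activated.

If $\xi_\alpha=0$, let $R_\alpha$ be the set of members of $M$ conflicting with $\alpha$. If $\xi_\alpha=1$, let $R_\alpha$ be the set of activated elements whose only activated conflict is $\alpha$. In both cases $R_\alpha$ has at most one element in each class of $\alpha$, so $|R_\alpha|\le3$. Flipping $\xi_\alpha$ changes $M$ only within $R_\alpha\cup\{\alpha\}$. Hence the square of the change in $Z$ is at most $4(c_\alpha^2+\sum_{\beta\in R_\alpha}c_\beta^2)$.

An inactive $\alpha$ is flipped by resampling with probability $q_\alpha$. By the hypothesis on conflicts, the inactive elements contribute at most $4\sigma^2+4\sum_{\beta\in M}c_\beta^2$ to $V_+$. The sets $R_\alpha$ of the activated elements are disjoint, so these elements contribute at most $8\sum_\beta\xi_\beta c_\beta^2$. Thus $V_+\le4\sigma^2+12\sum_\beta\xi_\beta c_\beta^2$, and
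\[
\log\Ex\exp(V_+/12)\le\sigma^2/3+\sum_\beta q_\beta\big(\exp(c_\beta^2)-1\big)\le2.1\,\sigma^2 .
\]
Apply Fact \ref{fact:blm} with $\theta=12\lambda$. For $\lambda\le1/5$ we have $12\lambda^2/(1-12\lambda^2)\le23.1\lambda^2$, and the lemma follows.
\end{proof}

\section{Proof of Theorem 1}

Let $D$ be a $d$-regular digraph with split graph $H$, where $d$ is larger than a suitable absolute constant. Put
\[
\ell=\log d,\qquad p=1/\ell .
\]
All constants hidden in $O(\cdot)$ are absolute. Most of the work lies in the following lemma, which performs one round of coloring.

\begin{lem}\label{lem:round}
There is an absolute constant $C\ge1$ such that the following holds for all large $d$. Suppose $D$ has a $(w,\eps,m)$-state with $t\le d$ colors, where
\begin{equation}\label{eq:range}
w\ge1/d,\qquad\eps\le p,\qquad\ell^{9/2}\le m\le p/w .
\end{equation}
Then $D$ has a $(w',\eps',m')$-state with $t$ colors, where
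\[
w'=(1+p+Cp^2)w,\qquad\eps'=(1+p+Cp^2)\eps+C\ell^3w,\qquad m'=(1-p+Cp^2)m .
\]
\end{lem}

The term $C\ell^3w$ is what matters. A vertex loses the weight of only polylogarithmically many edges in a round, although its weight fluctuates by about $\sqrt{pw}$. We prove Lemma \ref{lem:round} in Sections 3.1 to 3.4 and derive the theorems in Section 3.5.

\begin{asm}\label{asm:state}
Until the end of Section 3.4, a $(w,\eps,m)$-state with $t\le d$ colors satisfying (\ref{eq:range}) is fixed. In particular $w\le\ell^{-11/2}$.
\end{asm}

\subsection{Properties of one round of random coloring}

Let $\Omega$ be the set of pairs $(e,i)$ with $W_i(e)>0$. Activate each pair $(e,i)$ independently with probability $pW_i(e)$. There are two kinds of classes.
\begin{enumerate}
\item For each edge $e$, the pairs $(e,i)$ form a class. Its total activation probability is at most $pmw\le p^2$, by (S1) and (S3).
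\item For each color $i$ and each path of $F_i$, say from $v$ to $u$, the pairs $(e,i)$ with $e$ incident to $u^+$ or $v^-$ form a class. Its total activation probability is at most $2p$, by (S2).
\end{enumerate}
By (S1) and Fact \ref{fact:valid}, each pair $(e,i)\in\Omega$ joins two different paths of $F_i$. It thus lies in three classes, and the pairs conflicting with it have total activation probability at most $5p$. So Lemma \ref{lem:conc} applies. Define $M$ as in that lemma, and give color $i$ to the edge $e$ for each $(e,i)\in M$.

\begin{obs}\label{obs:proper}
The result is a partial coloring. Indeed, no edge receives two colors, each new arc of color $i$ joins the end of one path of $F_i$ to the start of another, and no path of $F_i$ meets two new arcs of color $i$.
\end{obs}

Fix a color $i$. Everything below is defined for each color, but we drop $i$ from the notation and write $W=W_i$. Let $V$ and $V'$ be the sets of vertices of $H$ that are $i$-open before and after the round. For $v\in V$ and $e\in E(H)$ define
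\begin{itemize}
\item $\delta(v)=1-W(v)$, which lies in $[0,\eps]$;
\item $o_v$, the indicator that $v\in V'$;
\item $\kappa_e$, the indicator that $(e,i)\in M$;
\item $f_e$, the indicator that $e$ receives no color at all in this round.
\end{itemize}
Note that $1-o_v=\sum_{e\ni v}\kappa_e$. The \emph{surviving weight} of an edge $e=xy$ with $x,y\in V$ is
\[
U(e)=\frac{W(e)\,o_xo_yf_e}{1-p},
\]
and $U(e)=0$ for all other edges. The \emph{error} at $v\in V$ is
\[
r(v)=\frac{\delta(v)+\sum_{z\in V}W(vz)\,o_zf_{vz}}{1-p}-1,
\]
where the sum is over the neighbors of $v$. Hence
\begin{equation}\label{eq:err}
r(v)=U(v)+\frac{\delta(v)}{1-p}-1\qquad\text{for }v\in V' .
\end{equation}

Put $\sg(v)=1$ for $v\in X$ and $\sg(v)=-1$ for $v\in Y$. For $Q\subseteq V$ define
\[
\Phi(Q)=\sum_{v\in Q}\sg(v)\,o_v\,r(v),\qquad b(Q)=W(\partial Q)+\delta(Q).
\]
The next lemma shows that the edges inside $Q$ cancel from $\Phi(Q)$. For $e\in\partial Q$, let $\sg(e)$ be the sign of the end of $e$ that lies in $Q$.

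\begin{lem}\label{lem:identity}
For every $Q\subseteq V$,
\[
\Phi(Q)=\sum_{e\in\partial Q}\sg(e)\big(U(e)+\kappa_e-W(e)\big)+\sum_{v\in Q}\sg(v)\,\delta(v)\Big(\frac{o_v}{1-p}-1\Big).
\]
\end{lem}
\begin{proof}
By (\ref{eq:err}), $o_vr(v)=U(v)+\delta(v)o_v/(1-p)-o_v$ for every $v\in V$. Also $o_v=W(v)+\delta(v)-\sum_{e\ni v}\kappa_e$. Therefore
\[
o_vr(v)=\sum_{e\ni v}\big(U(e)+\kappa_e-W(e)\big)+\delta(v)\Big(\frac{o_v}{1-p}-1\Big).
\]
Multiply by $\sg(v)$ and sum over $Q$. An edge with both ends in $Q$ appears once with each sign.
\end{proof}

\begin{lem}\label{lem:means}
For $v\in V$, $e\in E(H)$ and $Q\subseteq V$ we have
\begin{enumerate}
\item[(a)] $\Ex o_v=1-p+O(p^2)$ and $\Ex U(e)=(1-p+O(p^2))W(e)$;
\item[(b)] $|\Ex r(v)|=O(p^2)$ and $|\Ex\Phi(Q)|=O(p^2)\,b(Q)$.
\end{enumerate}
\end{lem}
\begin{proof}
The bound $5p$ on conflicts gives $\Ex\kappa_e=(p+O(p^2))W(e)$. Summing over the edges at $v$ and using $1-p\le W(v)\le1$, we get $\Ex o_v=1-p+O(p^2)$.

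Let $e=xy$ with $W(e)>0$. If $o_x=o_y=0$, then either $(e,i)$ is activated, or two different pairs of color $i$ are activated, one at $x$ and one at $y$. This has probability at most $pw+p^2\le2p^2$. Hence $\Ex[o_xo_y]=1-2p+O(p^2)$. Moreover $\Pro(f_e=0)\le p^2$. It follows that $\Ex[o_xo_yf_e]=(1-p)^2+O(p^2)$, which proves (a). It also follows that $\Ex[o_xf_e]$ and $\Ex[o_yf_e]$ equal $1-p+O(p^2)$.

Consequently $\Ex r(v)=\delta(v)/(1-p)+W(v)-1+O(p^2)$, and this is $O(p^2)$ because $\delta(v)\le p$. Finally, in Lemma \ref{lem:identity} the term of an edge $e$ has mean $O(p^2)W(e)$, and the term of a vertex $v$ has mean $O(p^2)\delta(v)$.
\end{proof}

\begin{asm}\label{asm:eta}
We fix $\eta=K_0p^2$, where $K_0\ge10^6$ is an absolute constant so large that Lemma \ref{lem:means} gives $\Ex o_v\le1-p+\eta/2$, $|\Ex r(v)|\le\eta/2$ and $|\Ex\Phi(Q)|\le\eta\,b(Q)/4$.
\end{asm}

\begin{lem}\label{lem:local}
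Each of the following events has probability at most $d^{-30}$:
\begin{enumerate}
\item[(a)] for a given $v\in V$, the event that $|r(v)|>\eta$;
\item[(b)] for a given $v\in V(H)$, the event that $v$ is open in more than $(1-p+\eta)m$ colors after the round.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\alpha=(e,j)$, and let $z$ be the end of $e$ on the side of $H$ opposite to $v$. Adding $\alpha$ to $M$ can affect only the term of $z$ in $r(v)$, and only if $z$ is a neighbor of $v$ and either $j=i$ or $e=vz$. We take $c_\alpha=2W(vz)$ in these cases and $c_\alpha=0$ otherwise. For a given $z$ these pairs have total activation probability at most $p+p^2$. So $c=2w$ and $\sigma^2\le8p\sum_zW(vz)^2\le8pw$. Lemma \ref{lem:conc} with $\lambda=\pm p/(800w)$ and Markov's inequality give
\[
\Pro\big(|r(v)-\Ex r(v)|>p^2\big)\le2\exp\big(-p^3/(1600w)\big)\le2\exp(-\ell^{5/2}/1600)\le d^{-30}.
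\]

(b) The number of colors in which $v$ stays open has mean at most $(1-p+\eta/2)m$. Take $c_\alpha=1$ for the pairs whose edge is incident to $v$, and $c_\alpha=0$ otherwise. Then $\sigma^2\le pm$. With $\lambda=p/100$, the probability of exceeding the mean by $p^2m$ is at most $\exp(-p^3m/200)\le\exp(-\ell^{3/2}/200)\le d^{-30}$.
\end{proof}

\begin{lem}\label{lem:cut}
For every $Q\subseteq V$ and $z\ge0$,
\[
\Pro\Big(|\Phi(Q)|>\eta\big(U(\partial Q)+\delta(Q)\big)+z\Big)\le2\exp(-40pz).
\]
\end{lem}
\begin{proof}
Write $b=b(Q)$. For either choice of sign, let $Z=\pm\Phi(Q)-\eta(U(\partial Q)+\delta(Q))$. We have $\Ex U(\partial Q)\ge W(\partial Q)/2$ by Lemma \ref{lem:means}. So Assumption \ref{asm:eta} gives $\Ex Z\le-\eta b/4$.

For $v\in V$, let $\beta(v)$ be the $W$-weight of the edges of $\partial Q$ at $v$, increased by $\delta(v)$ if $v\in Q$. Then $\beta(v)\le1$ and $\sum_v\beta(v)\le2b$. Express $\Phi(Q)$ as in Lemma \ref{lem:identity}. Adding $(xy,i)$ to $M$ changes only $\kappa_{xy}$, $f_{xy}$, $o_x$ and $o_y$. Adding $(e,j)$ with $j\ne i$ changes only $f_e$. Since $(1+\eta)/(1-p)\le2$, we may take
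\[
c_{(xy,i)}=\mathbf 1[xy\in\partial Q]+2\beta(x)+2\beta(y),\qquad c_{(e,j)}=2W(e)\,\mathbf 1[e\in\partial Q]\quad(j\ne i).
\]
These numbers are at most $5$, and $\sum_\alpha q_\alpha c_\alpha\le pb+4pb+2p^2b\le6pb$. Hence $\sigma^2\le30pb$. For $\lambda=40p$ we have $50\lambda^2\sigma^2\le60000p^2\lambda b\le\lambda\eta b/4$. Lemma \ref{lem:conc} now gives $\Ex\exp(\lambda Z)\le1$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Selection of a good outcome}

There are too many sets $Q$ for Lemma \ref{lem:cut} to be applied to all of them. We apply it only to sets that have a short description. Put $\rho=72\ell w$, which is less than $1$. For $S\subseteq V$ define
\[
\widehat S=\{v\in V:\ W(v,S)\ge\rho/2\}.
\]
This set is determined before the round, and each of its vertices has a neighbor in $S$. Since $\sum_vW(v,S)\le|S|$, we have
\begin{equation}\label{eq:hatsize}
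|\widehat S|\le2|S|/\rho .
\end{equation}

\begin{lem}\label{lem:good}
There is an outcome of the round in which every vertex of $H$ is open in at most $(1-p+\eta)m$ colors, and in which the following hold for every color:
\begin{align}
|r(v)|&\le\eta&&\text{for all }v\in V,\label{eq:pointwise}\\
|\Phi(\widehat S)|&\le\eta\big(U(\partial\widehat S)+\delta(\widehat S)\big)+\ell^2|S|&&\text{for all }S\subseteq V.\label{eq:sample}
\end{align}
\end{lem}
\begin{proof}
Call a nonempty set $S$ \emph{linked} if it is connected in the graph that joins vertices at distance at most $3$ in $H$. That graph has maximum degree at most $2d^3$. So the number of linked sets of size $s$ containing a given vertex is at most $(2\mathrm{e}d^3)^{s-1}\le d^{4(s-1)}$.

Our bad events are the events of Lemma \ref{lem:local}, and the failure of (\ref{eq:sample}) for a color and a linked set $S$. The \emph{base} of an event is $\{v\}$ or $S$ respectively, and the size of an event is the size of its base. By Lemma \ref{lem:cut}, (\ref{eq:sample}) fails with probability at most $2d^{-40|S|}$. Thus every event of size $s$ has probability at most $d^{-30s}$.

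Each event is determined by which pairs $(e,j)$ lie in $M$, where $e$ ranges over the edges having an end within distance $2$ of the base. For a base of size $s$ there are at most $2d^4s$ such pairs. The three classes of a pair contain at most $5d$ pairs altogether. So whether a pair lies in $M$ depends on at most $5d$ activations, and each activation influences at most $5d$ pairs. An event of size $s$ therefore depends on at most $10d^5s$ activations. Conversely, if an event depends on a given activation, then its base contains one of at most $20d^3$ specified vertices. There are three types of events and at most $d$ colors, so this allows at most $60d^4\cdot d^{4(s-1)}\le d^{10s}$ events of size $s$. By Fact \ref{fact:lll} with $N=d^{10}$, some outcome avoids all bad events.

It remains to check (\ref{eq:sample}) for an arbitrary $S$. Let $S_1,\dots,S_k$ be its maximal linked subsets. Any two of them are at distance at least $4$, so no vertex has neighbors in two of them. Hence $\widehat S$ is the disjoint union of the sets $\widehat S_j$, and no edge of $H$ joins two of these sets. Each of $\Phi(\widehat S)$, $U(\partial\widehat S)$, $\delta(\widehat S)$ and $|S|$ is then the sum of the corresponding quantities for the $S_j$. So (\ref{eq:sample}) follows from the triangle inequality.
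\end{proof}

\begin{asm}\label{asm:good}
From now on we fix an outcome as in Lemma \ref{lem:good}. By (\ref{eq:err}) and (\ref{eq:pointwise}), $0.98\le U(v)\le2$ for every $v\in V'$.
\end{asm}

\subsection{The structure of the cuts in a good outcome}

We now show that every set of surviving vertices is close to a set $\widehat S$ with $S$ small. The accuracy depends on the surviving weight of its boundary.

\begin{lem}\label{lem:approx}
For every $Q\subseteq V'$ there is a set $S\subseteq Q$ with $|S|\le3\rho|Q|$ such that
\[
\big|(\widehat S\cap V')\,\triangle\,Q\big|\le10\,U(\partial Q)+|Q|/d .
\]
\end{lem}
\begin{proof}
We may suppose $Q\ne\emptyset$. Call a vertex $v\in V'$ \emph{clear} if either $v\in Q$ and $W(v,Q)\ge3/4$, or $v\notin Q$ and $W(v,Q)\le1/4$.

Suppose $v\in V'$ is not clear. Then the edges at $v$ outside $\partial Q$ have $W$-weight less than $3/4$, and hence $U$-weight at most $0.78$. As $U(v)\ge0.98$, the edges of $\partial Q$ at $v$ have $U$-weight at least $1/5$. So at most $10\,U(\partial Q)$ vertices of $V'$ are not clear.

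Put each vertex of $Q$ into $S$ independently with probability $\rho$. Then $W(v,S)$ is a sum of independent variables in $[0,w]$ with mean $\rho W(v,Q)$. Apply Fact \ref{fact:chernoff} with $\mu=3\rho/4$ or $\mu=\rho/4$. It shows that a clear vertex lies in $\widehat S\triangle Q$ with probability at most $\exp(-\rho/(24w))=d^{-3}$. Only vertices in $Q$ or adjacent to $Q$ can lie in $\widehat S\triangle Q$, and there are at most $2d|Q|$ of these. By Markov's inequality, the probability that more than $|Q|/d$ clear vertices lie in $\widehat S\triangle Q$ is at most $2/d$. The probability that $|S|>3\rho|Q|$ is at most $1/3$. Some choice of $S$ avoids both events.
\end{proof}

\begin{lem}\label{lem:allcuts}
Let $\zeta=31\eta$ and $\tau=6\eta\eps+217\ell^3w$. For every $Q\subseteq V'$,
\[
|\Phi(Q)|\le\zeta\,U(\partial Q)+\tau|Q| .
\]
\end{lem}
\begin{proof}
Take $S$ from Lemma \ref{lem:approx}, and let $g=|(\widehat S\cap V')\triangle Q|$. Vertices outside $V'$ contribute nothing to $\Phi$ and carry no $U$-weight. So (\ref{eq:pointwise}) and Assumption \ref{asm:good} give
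\[
|\Phi(Q)-\Phi(\widehat S)|\le\eta g,\qquad U(\partial\widehat S)\le U(\partial Q)+2g .
\]
By (\ref{eq:hatsize}) we have $|\widehat S|\le6|Q|$, so $\delta(\widehat S)\le6\eps|Q|$. Also $\ell^2|S|\le216\ell^3w|Q|$. Substituting in (\ref{eq:sample}), we obtain
\[
|\Phi(Q)|\le\eta\,U(\partial Q)+3\eta g+(6\eta\eps+216\ell^3w)|Q| .
\]
Finally, $3\eta g\le30\eta\,U(\partial Q)+w|Q|$, because $3\eta\le1$ and $w\ge1/d$.
\end{proof}

\subsection{Modification of the surviving weights to get a new state}

\begin{lem}\label{lem:exchange}
Let $\eps^*=\eps/(1-p)+2\tau$. There is a function $W^*$ on $E(H)$ with $0\le W^*\le(1+\zeta)U$ and $1-\eps^*\le W^*(v)\le1$ for all $v\in V'$.
\end{lem}
\begin{proof}
Let $X'=X\cap V'$ and $Y'=Y\cap V'$. We apply Fact \ref{fact:flow} to $H[V']$ with $\Gamma=(1+\zeta)U$ and $h=1-\eps^*$. Note that $0\le h\le1$ for large $d$. Let $A\subseteq X'$ and $B\subseteq Y'$. We verify the first inequality of Fact \ref{fact:flow}. The second follows in the same way with the sides interchanged, since Lemma \ref{lem:allcuts} bounds an absolute value.

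The inequality is trivial if $|B|\ge|A|$, so let $|B|<|A|$. Put $Q=A\cup B$, $U_1=U(A,Y'\setminus B)$ and $U_2=U(X'\setminus A,B)$. Then $U(\partial Q)=U_1+U_2$ and $|Q|\le2|A|$. By (\ref{eq:err}),
\[
\Phi(Q)=U_1-U_2+\frac{\delta(A)-\delta(B)}{1-p}-|A|+|B| .
\]
Lemma \ref{lem:allcuts} says that this is at least $-\zeta(U_1+U_2)-2\tau|A|$. Rearranging, and using $\zeta\le1$ and $\delta(B)\ge0$, we get
\[
|B|+(1+\zeta)U_1\ \ge\ |A|-\frac{\delta(A)}{1-p}-2\tau|A|+(1-\zeta)U_2\ \ge\ (1-\eps^*)|A| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Take the partial coloring produced by the good outcome. For each color $i$, take $W^*$ from Lemma \ref{lem:exchange}. If $W^*(e)>0$ then $U(e)>0$, so $e$ is uncolored and $i$ is a candidate for it. Let $W'_i$ be obtained from $W^*$ by giving weight zero to each edge that has an $i$-critical path in the new coloring. Then (S1) holds by Fact \ref{fact:valid}.

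All weights are at most $(1+\zeta)w/(1-p)=(1+p+O(p^2))w\le2w$. By Fact \ref{fact:unique}, each vertex loses the weight of at most one edge in passing from $W^*$ to $W_i'$. So (S2) holds with $\eps$ replaced by
\[
\eps^*+2w=(1+p+O(p^2))\eps+O(\ell^3w).
\]
By Lemma \ref{lem:good}, (S3) holds with $m$ replaced by $(1-p+O(p^2))m$. A sufficiently large absolute constant $C$ covers all three estimates.
\end{proof}

\subsection{Getting a decomposition into linear forests}

We first repeat Lemma \ref{lem:round} until almost nothing is open.

\begin{lem}\label{lem:phase}
Let $d$ be large, and let $t=\lfloor\exp(-4C)\,d/\ell\rfloor$. Every digraph with all indegrees and outdegrees at most $d$ has $t$ arc disjoint directed linear forests whose removal leaves all indegrees and outdegrees at most $d-t+4C\ell^5$.
\end{lem}
\begin{proof}
It suffices to prove this for a $d$-regular digraph $D$ containing the given one. To construct $D$, take the given digraph and a disjoint copy with all arcs reversed, in which $v'$ is the copy of $v$. Add the arc $vv'$ if $v$ has outdegree less than $d$, and add the arc $v'v$ if $v$ has indegree less than $d$. After at most $d$ repetitions of this step the digraph is $d$-regular.

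Define
\[
w_j=\frac{(1+p+Cp^2)^j}{d},\qquad\eps_j=C\ell^3jw_j,\qquad m_j=(1-p+Cp^2)^j\,t .
\]
The empty coloring with all weights equal to $1/d$ is a $(w_0,\eps_0,m_0)$-state, since $D$ has no loops. Let $J$ be the least index with $w_J\ge1/(4C\ell^6)$. Then $J\le2\ell^2$, because $(1+p)^{\lfloor2\ell^2\rfloor}\ge d$. We have $1\le(1+p+Cp^2)(1-p+Cp^2)\le\exp(2Cp^2)$. Hence, for $j\le J$,
\[
t/d\ \le\ m_jw_j\ \le\ \exp(4C)\,t/d\ \le\ p .
\]
For $j<J$ we also have $\eps_j\le2C\ell^5w_j\le p$ and $m_j\ge4C\ell^6t/d\ge\ell^{9/2}$. Thus (\ref{eq:range}) holds for every $j<J$. Moreover $(1+p+Cp^2)\eps_j+C\ell^3w_j\le\eps_{j+1}$. By Lemma \ref{lem:round} and induction, $D$ has a $(w_J,\eps_J,m_J)$-state.

In this state each vertex of $H$ is open in at most $m_J\le p/w_J\le4C\ell^5$ colors. So at least $t-4C\ell^5$ of its $d$ edges are colored.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dir}]
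Put $\gamma=\exp(-4C)/2$. There is an absolute constant $d_0$ such that, for each degree bound $d'\ge d_0$, Lemma \ref{lem:phase} applies and lowers the bound to an integer that is at most $(1-\gamma/\log d')d'$. Starting from $d$, apply the lemma repeatedly until the bound falls below $d_0$. Each application multiplies the bound by at most $1-\gamma/\log d$, so there are $O(\log^2d)$ applications. In each of them, the number of forests removed exceeds the drop in the bound by $O(\log^5d)$. So at most $d+O(\log^7d)$ forests are removed in all.

Each remaining arc shares a vertex with fewer than $4d_0$ others. The remaining arcs can therefore be split greedily into $4d_0$ matchings, and a matching is a directed linear forest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Join the vertices of odd degree in $G$ to a new vertex, and orient each component along an Euler tour. This orients $G$ with all indegrees and outdegrees at most $\lceil\Delta/2\rceil$. Apply Theorem \ref{thm:dir} with $d=\max\{2,\lceil\Delta/2\rceil\}$, which is at most both $\Delta$ and $\Delta/2+1$. Forgetting the directions, we obtain a partition of $E(G)$ into at most $\Delta/2+1+K'\log^7\Delta$ linear forests. Since $\Delta\ge2$, this is at most $\Delta/2+K\log^7\Delta$ for a suitable absolute constant $K$.
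\end{proof}

\begin{thebibliography}{99}
\bibitem{AEH} J. Akiyama, G. Exoo and F. Harary, Covering and packing in graphs III: Cyclic and acyclic invariants, \emph{Math. Slovaca} 30 (1980).
\bibitem{AEH2} J. Akiyama, G. Exoo and F. Harary, Covering and packing in graphs IV: Linear arboricity, \emph{Networks} 11 (1981).
\bibitem{Alon} N. Alon, The linear arboricity of graphs, \emph{Israel J. Math.} 62 (1988).
\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, Wiley.
\bibitem{BBFP} M. Basavaraju, A. Bishnu, M. Francis and D. Pattanayak, The linear arboricity conjecture for 3-degenerate graphs, \emph{Proceedings of WG 2020}.
\bibitem{BC} M. Basavaraju and L. S. Chandran, Acyclic edge coloring of 2-degenerate graphs, arXiv:0803.2433 (2008).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, Concentration inequalities using the entropy method, \emph{Ann. Probab.} 31 (2003).
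\bibitem{CDG} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel and A. M\"uyesser, New bounds for linear arboricity and related problems, preprint (2025).
\bibitem{EP} H. Enomoto and B. P\'eroche, The linear arboricity of some regular graphs, \emph{J. Graph Theory} 8 (1984).
\bibitem{FFJ} A. Ferber, J. Fox and V. Jain, Towards the linear arboricity conjecture, \emph{J. Combin. Theory Ser. B} 142 (2020).
\bibitem{GKO} S. Glock, D. K\"uhn and D. Osthus, Optimal path and cycle decompositions of dense quasirandom graphs, \emph{J. Combin. Theory Ser. B} 118 (2016).
\bibitem{GKK} A. Goel, M. Kapralov and S. Khanna, Perfect matchings via uniform sampling in regular bipartite graphs, \emph{ACM Trans. Algorithms} 6 (2010).
\bibitem{Gul} F. Guldan, The linear arboricity of 10-regular graphs, \emph{Math. Slovaca} 36 (1986).
\bibitem{Har} F. Harary, Covering and packing in graphs I, \emph{Ann. New York Acad. Sci.} 175 (1970).
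\bibitem{Hof} A. J. Hoffman, Some recent applications of the theory of linear inequalities to extremal combinatorial analysis, \emph{Proc. Sympos. Appl. Math.} 10 (1960).
\bibitem{Kahn} J. Kahn, Asymptotically good list-colorings, \emph{J. Combin. Theory Ser. A} 73 (1996).
\bibitem{Kar} D. R. Karger, Random sampling in cut, flow, and network design problems, \emph{Math. Oper. Res.} 24 (1999).
\bibitem{KW} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982).
\bibitem{LP} R. Lang and L. Postle, An improved bound for the linear arboricity conjecture, \emph{Combinatorica} 43 (2023).
\bibitem{NP} A. Nakayama and B. P\'eroche, Linear arboricity of digraphs, \emph{Networks} 17 (1987).
\bibitem{Per} B. P\'eroche, NP-completeness of some problems of partitioning and covering in graphs, \emph{Discrete Appl. Math.} 8 (1984).
\bibitem{Rodl} V. R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985).
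\bibitem{Sap} A. A. Sapozhenko, On the number of connected subsets with given cardinality of the boundary in bipartite graphs, \emph{Metody Diskret. Analiz.} 45 (1987).
\bibitem{Wdo} R. Wdowienski, Orientation-based edge-colorings and linear arboricity of multigraphs, \emph{J. Graph Theory} 102 (2023).
\bibitem{Wu} J.-L. Wu, On the linear arboricity of planar graphs, \emph{J. Graph Theory} 31 (1999).
\bibitem{WW} J.-L. Wu and Y.-W. Wu, The linear arboricity of planar graphs of maximum degree seven is four, \emph{J. Graph Theory} 58 (2008).
\end{thebibliography}

\end{document}
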